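\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Termination shocks in subsonic streams]
{Termination shocks and a d'Alembert paradox\\ for steady compressible Euler flows\\ of stellar winds in subsonic streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
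Parker's model is the classical description of a supersonic stellar wind in a subsonic interstellar stream. The wind crosses a closed transonic shock and leaves through a tail of bounded width, which a contact discontinuity separates from the ambient gas. We prove that for an isotropic wind the three-dimensional steady Euler system has no such solution, at any subsonic Mach number $M>0$, even among weak solutions without symmetry: the wind must carry a positive thrust. We then construct solutions of Parker's type for small $M$ and an open set of axisymmetric winds, $O(M)$-close to an isotropic one, which carry the appropriate thrust. The shock and the contact discontinuity are both free. The main difficulty is that the vorticity produced at the shock grows with the distance from the star and acts back on the shock through a nonlocal operator, whose norm is unbounded as $M\to0$.
\end{abstract}
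\maketitle
\tableofcontents

\section{Introduction}\label{sec1}
In 1961 Parker \cite{Parker} described the steady flow to be expected when a star with a supersonic wind moves through interstellar gas at a subsonic speed. The wind is slowed down by a closed transonic shock, the \emph{termination shock}. It then turns downstream and fills a tail of bounded width. A contact discontinuity, the \emph{heliopause}, separates it from the interstellar gas. Parker approximated the flow outside the shock by a point source in a uniform incompressible stream, so that the heliopause is the surface of Rankine's half-body. This approximation was refined in \cite{SN,NS,NL} and remains in use, see for example \cite{RKF}; for numerical work we refer to \cite{KI}. To our knowledge, it has not been decided whether the Euler system has solutions of this form. That question is the subject of this paper.

The mathematical theory of spherical transonic shocks deals with bounded domains, where a pressure is prescribed at the exit. Stability was proved by Bae and Feldman \cite{BF} for a non-isentropic potential model, and by Weng, Xie and Xin \cite{WXX} for axisymmetric Euler flows in perturbed conic nozzles. Liu, Xu and Yuan \cite{LXY} treated three-dimensional Euler flows in a spherical shell under a spectral condition on the background solution, and Weng \cite{Weng} treated a hemispherical shell without that condition. In unbounded domains there are results for nearly parallel plane flows, for instance \cite{CCF} on transonic shocks and \cite{BP} on contact discontinuities. Parker's flow is close neither to a radial flow nor to a parallel one, and its contact discontinuity passes through a stagnation point.

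For the isotropic wind considered by Parker, the answer turns out to be negative. In incompressible potential flow it is classical that a half-body has no drag \cite{PT}; for bounded bodies in subsonic flow see Finn and Gilbarg \cite{FG}. We prove a statement of this kind for compressible flows with arbitrary tails of bounded width, without assuming any rate of convergence at infinity. The stream therefore gives no momentum to the wind, and all the momentum that leaves through the tail must come from the star. An isotropic wind supplies none.

Our second result is that Parker's configuration does occur once this momentum is supplied. Here the difficulty is the vorticity. A variation of size $\eta$ in the total pressure behind the shock induces velocities of size $\eta r^2$ at distance $r$. At the heliopause, where $r\sim M^{-1/2}$, these are comparable with the stream as soon as $\eta\sim M^2$. They also act back on the first three non-constant spherical harmonics of the shock conditions, with factors of order $M^{-1}$, $M^{-1/2}$ and $\log(1/M)$. We divide these three conditions by their factors and identify a limit operator. Its first two harmonics are integrals over the whole half-body, and we show that it is invertible for every background shock. Eliminating the transported quantities and separating variables in the resulting nonlocal problem is a method used in \cite{LXY}. We also use Crocco's variables and the substitution principle of Munk and Prim \cite{MP}, which removes the jump across the heliopause.

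Below we state Problem (P) and the two theorems. Section \ref{sec2} proves the non-existence theorem. Section \ref{sec3} reduces the existence problem to a div-curl system, Section \ref{sec4} studies its linearization, and Section \ref{sec5} solves it by a fixed-point argument.

\subsection{The stellar wind problem}
We consider a polytropic gas with adiabatic exponent $\gamma>1$, density $\rho$, velocity $u$, pressure $p$ and sonic speed $c=\sqrt{\gamma p/\rho}$. The steady Euler system is
\begin{equation}\label{euler}
\di(\rho u)=0,\qquad \di(\rho u\otimes u)+\nabla p=0,\qquad \di(\rho Bu)=0,
\end{equation}
where $B=\frac12|u|^2+\frac{c^2}{\gamma-1}$. For $x\in\R^3$ we write $r=|x|$, $e_r=x/r$ and $\mu=\cos\theta=x_1/r$. The distance to the $x_1$-axis is $y$, and $e_\varphi=e_1\times x/y$. A field is \emph{axisymmetric} if it is invariant under rotations about this axis, and has \emph{no swirl} if its $e_\varphi$-component vanishes. Let $Z_a$ be the set of points at distance less than $a$ from the half-line $\{x_1\ge0,\ y=0\}$.

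On a sphere $r=r_0$ we prescribe the \emph{wind} $W=(\rho,u,p)$, with $u\cdot e_r>c$. Its mass flux and its \emph{thrust} are
\[
Q=\int_{r=r_0}\rho u\cdot e_r\dd S>0,\qquad F=\int_{r=r_0}(\rho u_1\,u\cdot e_r+p\mu)\dd S .
\]
At infinity we prescribe a constant \emph{stream} $(\rho_\infty,Ue_1,p_\infty)$ with Mach number $M=U/c_\infty\in(0,1)$.

\begin{definition}\label{def}
A \emph{wind flow} is a bounded weak solution of \eqref{euler} in $\{r>r_0\}$, with $\rho,p>0$ and continuous near $r=r_0$ up to this sphere, together with a measurable set $T$ (the region filled by the wind), such that:
\begin{itemize}
\item[1)] $T$ contains a shell $\{r_0<r<r_1\}$, and $\di(1_T\rho u)=0$;
\item[2)] $T\subset Z_a$ for some $a$, and outside $Z_a$ the flow is continuous and irrotational, with the same $B$ and $p/\rho^\gamma$ as the stream;
\item[3)] $p\to p_\infty$ as $r\to\infty$, and $(\rho,u)\to(\rho_\infty,Ue_1)$ as $r\to\infty$ outside $T$.
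\end{itemize}
\end{definition}

Condition 2) says that the tail has bounded width and that, away from it, the interstellar gas is an unshocked potential flow. Inside $Z_a$ any pattern of shocks, vortex sheets and recirculation is allowed.

\medskip
\fbox{\parbox{0.9\textwidth}{Problem (P): Given the wind $W$ and the stream, find a wind flow equal to $W$ on $r=r_0$.}}

\subsection{Main results}
\begin{theorem}\label{thm1}
Let $0<M<1$. Every solution of Problem (P) satisfies
\begin{equation}\label{thrust}
F=\lim_{R\to\infty}\frac1R\int_{T\cap\{R<r<2R\}}\rho u_1^2\dd x\ \ge\ \frac{Q^2}{\pi a^2\sup\rho}\ >\ 0 .
\end{equation}
In particular, Problem (P) has no solution if the wind is isotropic or, more generally, symmetric under $x\mapsto-x$.
\end{theorem}

For the existence theorem, fix an isotropic supersonic wind $W_0=(\rho_0,q_0e_r,p_0)$ with Bernoulli constant $B_0$, and put $c_w=\sqrt{(\gamma-1)B_0}$. If a spherical shock is placed in this wind, the total pressure behind it decreases strictly from a value $P_*$ to $0$ as its radius increases from $r_0$ to $\infty$; see \eqref{kappa}. We fix $p_\infty\in(0,P_*)$ and let $r_s$ be the radius at which this total pressure equals $p_\infty$. For $d\in\R^4$ define the \emph{dipolar wind}
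\[
W_d=W_0+(d_1\mu,\ d_2\mu e_r+d_3e_1,\ d_4\mu).
\]

\begin{theorem}\label{thm2}
Let $D>0$. There are $\delta_0,C>0$, and for each $\delta\in(0,\delta_0]$ there is $M_0>0$, with the following property. Let $0<M\le M_0$, let $\rho_\infty>0$ be arbitrary, and let $W$ be an axisymmetric wind without swirl such that, for some $d$ with $|d|\le DM$,
\begin{equation}\label{hyp}
\norm{W-W_d}_{C^6}\le\delta^2M^2,\qquad \Big|\frac{F}{Qc_w}-M\Big|\le\delta^2M .
\end{equation}
Then Problem (P) has an axisymmetric solution with the following structure.
\begin{itemize}
\item[(i)] There is one shock, $r=r_s(1+\xi(e_r))$, with $\norm{\xi}_{C^{3,1/2}(\Sp)}\le CM$. It satisfies the entropy condition. The flow is supersonic inside it and subsonic everywhere outside it.
\item[(ii)] The outer boundary of $T$ is a connected $C^1$ surface of revolution $\Gamma$, on which
\[
\Big|\frac{2\pi\gamma p_\infty M}{Qc_w}\,r^2(1-\mu)-1\Big|\le C\delta .
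\]
\item[(iii)] Outside the shock, the flow is continuous up to $\Gamma$ from either side. The pressure is continuous across $\Gamma$, and the velocity on both sides is tangent to $\Gamma$.
\end{itemize}
\end{theorem}

\begin{remark}
The wind $((1+3c_wM\mu/q_0)\rho_0,\,q_0e_r,\,p_0)$ has $F=Qc_wM$. So for large $D$ the theorem applies to it and to all nearby axisymmetric winds without swirl. The surface $r^2(1-\mu)=\mathrm{const}$ in (ii) is that of Rankine's half-body. Its tail has radius of order $M^{-1/2}$. By \eqref{thrust}, a tail of this width and of bounded density requires a thrust at least of order $M$, so the order of the anisotropy cannot be lowered.
\end{remark}

\begin{remark}
Theorem \ref{thm1} does not exclude flows outside Parker's picture, such as unsteady flows or flows whose tails widen indefinitely. We make no claim of uniqueness in Theorem \ref{thm2}.
\end{remark}

\section{The thrust of the wind}\label{sec2}
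Let $A_R=\{R<r<2R\}$ and $B_R=\{r<R\}$. The point of the following lemma is that the bound is $o(R)$, and not just $O(R)$.

\begin{lemma}\label{lem21}
Every wind flow satisfies $\int_{A_R\setminus Z_a}|u-Ue_1|^2\dd x=o(R)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1.} The exterior of $Z_a$ is simply connected, so $u-Ue_1=\nabla\phi$ there. Let $\chi$ be a smooth cut-off with bounded gradient, equal to $1$ on $Z_{3a/2}$ and supported in $Z_{2a}$. Replace $\phi$ by $(1-\chi)\phi+\chi\,\phi(x_1,3a,0)$. Each point of the support of $\nabla\chi$ is joined to $(x_1,3a,0)$ by a path of bounded length outside $Z_a$. Hence the new $\phi$ is $C^1$ in $\R^3$, and $\nabla\phi\to0$ at infinity.

Let $\mathbf m$ be the field $\rho u-\rho_\infty Ue_1$, cut off near the star. It is bounded, and $\di\mathbf m$ is bounded with compact support. By Bernoulli's law, outside $Z_{2a}$ and for large $r$,
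\begin{equation}\label{eq21}
\mathbf m=\mathsf A\nabla\phi+N(\nabla\phi),\qquad \mathsf A=\rho_\infty\operatorname{diag}(1-M^2,1,1),
\end{equation}
where $N$ is smooth near $0$, $N(0)=0$ and $N'(0)=0$.

\emph{Step 2.} We use Campanato's comparison argument at large scales. Let $g_R$ be the mean of $\nabla\phi$ over $B_R$, and let $E(R)^2$ be the mean of $|\nabla\phi-g_R|^2$ over $B_R$. Fix $K>2$ and $\vartheta\in(0,1)$. There is $R_1$ such that, for all large $R$,
\[
|\mathbf m-\mathsf A\nabla\phi-N(g_{KR})|\le\vartheta|\nabla\phi-g_{KR}|+C\,1_{Z_{2a}\cup B_{R_1}} .
\]
Let $\phi'$ solve $\di(\mathsf A\nabla\phi')=0$ in $B_{KR}$, with $\phi'=\phi$ on the boundary. Since $Z_{2a}\cap B_{KR}$ has volume $O(KR)$, the energy estimate bounds the root mean square of $\nabla(\phi-\phi')$ on $B_{KR}$ by $C\vartheta E(KR)+C'/R$. Here only $C'$ depends on $K$ and $\vartheta$. The interior estimate for $\nabla^2\phi'$ then gives
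\[
E(R)\le C(K^{-1}+\vartheta K^{3/2})E(KR)+C'/R .
\]
Choose $K$, and then $\vartheta$, so that the coefficient of $E(KR)$ is at most $\frac12$. As $E$ is bounded, iteration yields $E(R)\le C/R$. Hence $|g_{2R}-g_R|\le C/R$. Since $g_R\to0$, we obtain
\begin{equation}\label{eq22}
\int_{B_R}|\nabla\phi|^2\dd x\le CR\qquad\text{for large }R.
\end{equation}

\emph{Step 3.} Let $\bar\phi_R$ be the mean of $\phi$ over $B_R$. By \eqref{eq22}, the functions $\phi(Rx)-\bar\phi_R$ are bounded in $H^1_{\rm loc}(\R^3)$. By \eqref{eq21}, any weak limit $\phi_*$ as $R\to\infty$ solves $\di(\mathsf A\nabla\phi_*)=0$ off a half-line. A half-line has zero capacity, so the equation holds in $\R^3$. Moreover $\int_{B_K}|\nabla\phi_*|^2\le CK$ for all $K\ge1$, and $\phi_*$ has mean zero on $B_1$. Thus $\phi_*=0$, and Rellich's theorem gives
\begin{equation}\label{eq23}
\int_{B_{4R}}|\phi-\bar\phi_R|^2\dd x=o(R^3).
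\end{equation}

\emph{Step 4.} Test $\di\mathbf m=0$ with $\chi_R(\phi-\bar\phi_R)$, where $0\le\chi_R\le1$ equals $1$ on $A_R$, is supported in $\{R/2<r<4R\}$, and has gradient $O(1/R)$. The part of the integral over $Z_{2a}$ is $o(R)$, because there $\mathbf m=O(1)$, $\nabla\phi=o(1)$, $\phi-\bar\phi_R=o(R)$, and the volume is $O(R)$. Outside $Z_{2a}$ we have $\mathbf m\cdot\nabla\phi\ge C^{-1}|\nabla\phi|^2$ and $|\mathbf m|\le C|\nabla\phi|$. The term containing $\nabla\chi_R$ is therefore $o(R)$ by \eqref{eq22} and \eqref{eq23}. This proves the bound on $A_R\setminus Z_{2a}$. On $A_R\cap Z_{2a}\setminus Z_a$ it follows from condition 3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The fields $G=\rho(u_1-U)u+(p-p_\infty)e_1$ and $1_T\rho u$ are divergence free. Using piecewise linear radial test functions, we get
\[
F-UQ=\frac1R\int_{A_R}G\cdot e_r\dd x,\qquad Q=\frac1R\int_{T\cap A_R}\rho u\cdot e_r\dd x .
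\]
Outside $Z_a$, Bernoulli's law gives $p-p_\infty=-\rho_\infty U(u_1-U)+O(|u-Ue_1|^2)$, so $G=O(|u-Ue_1|^2)$. By Lemma \ref{lem21} this region contributes $o(1)$ to the first identity. The set $Z_a\cap A_R$ has volume $(\pi a^2+o(1))R$. On it, $e_r=e_1+o(1)$ and $G=1_T\rho(u_1-U)u+o(1)$. Therefore
\[
F=\frac1R\int_{T\cap A_R}\rho u_1^2\dd x+o(1),\qquad Q=\frac1R\int_{T\cap A_R}\rho u_1\dd x+o(1).
\]
The Cauchy--Schwarz inequality gives \eqref{thrust}. If the wind is symmetric under $x\mapsto-x$, the integrand defining $F$ is odd, so $F=0$.
\end{proof}

\section{Reformulation of Problem (P)}\label{sec3}
From now on we assume the hypotheses of Theorem \ref{thm2}. By scaling, $r_s=1$ and $p_\infty=1$. We put
\[
\alpha=\tfrac12,\qquad \eta=\delta M^2 .
\]
Constants $C$, and those in $O(\cdot)$, depend only on $\gamma,r_0,W_0,D$. We first choose $\delta$ small, and then $M$ small depending on $\delta$. Thus any quantity that is $o(M^2)$ for fixed $\delta$ is $O(\delta\eta)$.

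The norm of $C^{k,\alpha}(\Sp)$ is written $\norm{\cdot}_{k,\alpha}$. An axisymmetric function $s$ on $\Sp$ is regarded as a function of $\mu$, with derivative $s'$ and Legendre expansion $\sum s_\ell P_\ell(\mu)$. From $s'=-\p_\theta s/\sin\theta$ and Taylor's formula at the poles,
\begin{equation}\label{poles}
\sup|s'|+\operatorname{Var}s'\le C\norm{s}_{2,\alpha},\qquad \norm{s'}_{C^{1/2}[-1,1]}\le C\norm{s}_{3,\alpha}.
\end{equation}

A function has \emph{degree at most $n$} if on each sphere it is a combination of $P_0,\dots,P_n$. For a vector field we require a combination of $P_\ell e_r$ and $\nabla_{\Sp}P_\ell$, $\ell\le n$. It is \emph{dipolar} if only $\ell=1$ occurs. We use the following rule. Suppose that a function or field depends $O(3)$-equivariantly on a vector $e$, and is a polynomial of degree at most $n$ in $e$. Then for $e=e_1$ it has degree at most $n$, and it is dipolar if the dependence is linear. Indeed, by invariance under the stabilizer of $x$, its value at $x$ is a polynomial in $e\cdot e_r$ and $|e|^2$, or a combination of $e_r$ and $e$ with such coefficients. In particular, an equivariant quadratic expression in dipolar quantities and their derivatives has degree at most $2$.

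\subsection{Crocco's variables}
Put
\[
v=\frac{u}{\sqrt{(\gamma-1)B}},\qquad \varrho(v)=\Big(1-\frac{\gamma-1}2|v|^2\Big)^{\frac1{\gamma-1}},\qquad \jj(v)=\varrho(v)v,
\]
and let $e^{\gamma\sigma}$ be the total pressure. Then
\begin{equation}\label{phys}
p=e^{\gamma\sigma}\varrho^\gamma,\qquad \rho=\frac{\gamma e^{\gamma\sigma}\varrho}{(\gamma-1)B},\qquad \rho u\otimes u=\gamma e^{\gamma\sigma}\,\jj(v)\otimes v .
\end{equation}
The momentum flux does not involve $B$. The momentum equation follows from
\begin{equation}\label{crocco}
\di\jj(v)=0,\qquad v\times\curl v=\varrho^{\gamma-1}\nabla\sigma ,
\end{equation}
and the other two equations hold if, in addition, $B$ is constant on streamlines. The stream corresponds to
\[
v=\eps e_1,\qquad \eps=M\big(1+\tfrac{\gamma-1}2M^2\big)^{-1/2},\qquad \sigma=\sigma_\infty=-\log\varrho(\eps e_1)=O(M^2).
\]

Given a surface and an upstream state $(v^-,\sigma^-,B^-)$ with supersonic normal component, the Rankine--Hugoniot conditions determine the downstream state $(v^\sharp,\sigma^\sharp,B^-)$. By Prandtl's relation \cite{CF},
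\begin{equation}\label{RH}
\begin{gathered}
v^\sharp_{\rm tan}=v^-_{\rm tan},\qquad v^\sharp_nv^-_n=\frac2{\gamma+1}\Big(1-\frac{\gamma-1}2|v^-_{\rm tan}|^2\Big),\\
e^{\gamma\sigma^\sharp}\varrho(v^\sharp)v^\sharp_n=e^{\gamma\sigma^-}\varrho(v^-)v^-_n .
\end{gathered}
\end{equation}
The isotropic wind has $v^-=q^-(r)e_r$, with $r^2\varrho(q^-)q^-$ constant. For a spherical shock of radius $r$, with Mach numbers $M_-$ and $M_+$ on its two sides, \eqref{RH} gives
\begin{equation}\label{kappa}
\frac{\gamma r}2\frac{\mathrm d\sigma^\sharp}{\mathrm dr}=\frac{1-M_+^2}{M_-^2-1}-1=\frac{\gamma+1}{2\gamma M_-^2-\gamma+1}-1<0 .
\end{equation}
Let $-\kappa$ be the value of $\mathrm d\sigma^\sharp/\mathrm dr$ at $r=1$. The subsonic flow behind the shock $r=1$ has $\sigma=0$ and
\[
v_0=q(r)e_r,\qquad r^2\varrho_0q=m_0,\qquad \varrho_0=\varrho(v_0),
\]
with a constant $m_0>0$. It extends slightly into $r<1$. We put $\nu=(q^-(1)-q(1))/\kappa>0$.

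\subsection{The data on the shock}
Let $S=\{r=1+\xi(e_r)\}$ be axisymmetric, and let $\Omega=\{r>1\}$. The map
\[
\Phi(x)=x+\chi(r)\xi(e_r)e_r,
\]
with $\chi$ smooth, $\chi=1$ near $r=1$ and $\chi=0$ for $r\ge2$, sends $\Omega$ to the exterior of $S$. The supersonic flow with data $W$ and the relations \eqref{RH} define three functions on $\Sp$. The first is $\sigma^\sharp$. The second is
\[
j=\big(\jj(v^\sharp)-\jj(v_0)\big)\cdot n\,\frac{\mathrm dS}{\mathrm dS_{\Sp}} .
\]
The third, $\phi^\sharp$, is a primitive of the pull-back to $\Sp$ of the form $(v^--v_0)\cdot\mathrm dx$ on $S$. This form is exact, since the flow is axisymmetric without swirl.

\begin{lemma}\label{lem31}
There are dipolar functions $\xi^{(1)},j^{(1)},\phi^{(1)}$ of size $O(M)$, and functions $\xi^{(2)},j^{(2)},\phi^{(2)}$ of degree at most $2$ and size $O(M^2)$, with the following property. If $s$ is axisymmetric, $\norm s_{3,\alpha}\le\eta$, and
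\begin{equation}\label{xi}
\xi=\xi^{(1)}+\xi^{(2)}-s/\kappa,
\end{equation}
then, with a suitable additive constant in $\phi^\sharp$,
\begin{multline}\label{data}
\norm{\sigma^\sharp-\sigma_\infty-s}_{2,\alpha}+\norm{j-j^{(1)}-j^{(2)}+\gamma m_0s}_{2,\alpha}\\
+\norm{\phi^\sharp-\phi^{(1)}-\phi^{(2)}+\nu s}_{3,\alpha}\le C\delta\eta .
\end{multline}
Moreover, the first Legendre coefficients satisfy
\begin{equation}\label{match}
\phi^\sharp_1+\frac{j_1}{2\varrho_0(1)}=\frac32\eps+O(\delta^2M).
\end{equation}
\end{lemma}

\begin{proof}
Near the isotropic supersonic flow $U^{(0)}$, system \eqref{euler} is symmetric hyperbolic with $r$ as time. Let $U^{(1)}$ solve the linearized system with data $W_d-W_0$, and let $U^{(2)}$ solve the second-order system with zero data. Both are smooth. The first is dipolar and $O(M)$, and the second has degree at most $2$ and is $O(M^2)$. The sum $U^{(0)}+U^{(1)}+U^{(2)}$ solves \eqref{euler} up to $O(M^3)$. The energy estimate in $H^6(\Sp)$ \cite{BS} gives a solution with data $W$ on $r_0\le r\le2$, which differs from this sum by $O(\delta^2M^2+M^3)$ in $C^4$. By uniqueness it is axisymmetric without swirl.

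The quantities $\sigma^\sharp$, $j$ and $\mathrm d\phi^\sharp$ are smooth equivariant functions of $\xi$, $\nabla\xi$ and the upstream state on $S$. For the isotropic wind their linear parts in $\xi$ are
\[
-\kappa\xi,\qquad \gamma m_0\kappa\xi,\qquad \nu\kappa\,\mathrm d\xi .
\]
The third follows from the definition. In the first two, $\nabla\xi$ cannot occur, by rotation invariance. So they can be computed on spheres, where $e^{\gamma\sigma^\sharp}(m_0+j)=m_0$.

Now insert \eqref{xi} and expand to second order. Choose $\xi^{(1)}$ so that the first-order term of $\sigma^\sharp$ vanishes. Then choose $\xi^{(2)}$ so that its second-order term equals $\sigma_\infty+s$. The quadratic terms have degree at most $2$, and all the remaining terms are $O(\delta^2M^2+M^3)$. This proves \eqref{data}.

By conservation of momentum and the Rankine--Hugoniot conditions,
\[
F=\int_Se^{\gamma\sigma^\sharp}\big(\gamma v_1^\sharp\,\jj(v^\sharp)+\varrho(v^\sharp)^\gamma e_1\big)\cdot n\dd S .
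\]
The same integral vanishes for the state $(v_0,0)$. We subtract it and use $\sigma^\sharp=O(M^2)$, $v^\sharp-v_0=O(M)$ and $\mathrm d(\varrho^\gamma)=-\gamma\jj\cdot\mathrm dv$. This gives
\begin{align*}
F&=\gamma\int_{\Sp}\big(m_0\nabla_{\Sp}\phi^\sharp\cdot e_1+q(1)\mu j\big)\dd S+O(M^2)\\
&=\frac{8\pi\gamma m_0}3\Big(\phi_1^\sharp+\frac{j_1}{2\varrho_0(1)}\Big)+O(M^2).
\end{align*}
Since $Qc_w=4\pi\gamma m_0+O(M)$, \eqref{match} follows from \eqref{hyp}.
\end{proof}

\subsection{Problem (P1)}
The shock is now described by $s$, through \eqref{xi}. For an axisymmetric field $v$ without swirl outside $S$, put
\[
z=D\Phi^\top(v-v_0)\circ\Phi,\qquad J=\det D\Phi\;D\Phi^{-1}\,\jj(v)\circ\Phi .
\]
The second transformation leaves $m_0x/r^3$ unchanged, because $\Phi$ preserves rays. Hence
\begin{equation}\label{J}
J=m_0\frac x{r^3}+Az+\mathbf n(z)+r^{-2}\mathcal Q,\qquad A=\jj'(v_0),\quad \mathbf n(z)=\jj(z)-z .
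\end{equation}
Here $\mathbf n(z)=O(|z|^3)$. The function $\mathcal Q$ is smooth and equivariant in $(e_r,r^{-1})$ and $(z,\Phi-\mathrm{id},D\Phi-I)$, and it vanishes to second order in the last three variables. The matrix $A$ has eigenvalue $\varrho_0$ on tangential vectors and eigenvalue $a_0=-2m_0/(r^3q')>0$ on $e_r$. Near $r=\infty$ both eigenvalues are analytic in $r^{-4}$, and $A=I+O(r^{-4})$.

For a vorticity $\omega=\varpi\,e_1\times x$, with $\varpi$ axisymmetric, consider
\begin{equation}\label{divcurl}
\curl z=\omega,\quad \di J=0\quad\text{in }\Omega,\qquad J\cdot e_r=m_0+j\quad\text{on }r=1 .
\end{equation}
We label the streamlines of a solution by
\begin{equation}\label{t}
t=1-\frac1m\int_\mu^1r^2J\cdot e_r\dd\mu',\qquad m=m_0+j_0 .
\end{equation}
Then $J=-m\nabla t\times e_\varphi/y$, and $t=\pm1$ where $\mu=\pm1$. On $r=1$, $t$ is an increasing function of $\mu$. So there is a function $\Sigma$ on $[-1,1]$ with $\Sigma(t)=\sigma^\sharp-\sigma_\infty$ on $r=1$. Finally, let $\mathcal Tz$ be a primitive on $\Sp$ of the restriction of $z\cdot\mathrm dx$.

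\medskip
\fbox{\parbox{0.9\textwidth}{Problem (P1): Find $s$, $\varpi$ and $z$ satisfying \eqref{divcurl}, \eqref{vort} and \eqref{bc}.}}
\begin{gather}
\varpi=m^{-1}\det D\Phi\;\varrho(v\circ\Phi)^\gamma\,\Sigma'(t)\,1_{\{t>-1\}},\label{vort}\\
\Sigma(-1)=0,\qquad \mathcal Tz-\phi^\sharp\ \text{ is constant}.\label{bc}
\end{gather}

\begin{lemma}\label{lem32}
Suppose that Problem (P1) has a solution with $\norm s_{3,\alpha}\le\eta$, $t\le1$, and $z\in C(\overline\Omega)\cap W^{1,2}_{\rm loc}(\Omega)$ uniformly small. Then it defines a bounded weak solution of \eqref{euler} with data $W$, for which $S$ is an admissible transonic shock. Condition 1) of Definition \ref{def} holds if $T$ is the union of $\Phi(\{t>-1\})$ and the region between the star and $S$.
\end{lemma}

\begin{proof}
Regard $t$ as a function outside $S$. Where $t>-1$, let $\sigma=\sigma_\infty+\Sigma(t)$, and let $B$ be the value of $B^-$ at the points of $S$ with label $t$. Where $t\le-1$, give $\sigma$ and $B$ their values in the stream. Since $\Sigma(-1)=0$, $\sigma$ is locally Lipschitz.

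As $D\Phi(e_1\times x)=e_1\times\Phi$, \eqref{vort} says that $\curl v=m^{-1}\varrho^\gamma(\mathrm d\sigma/\mathrm dt)\,ye_\varphi$. Together with $\jj(v)=-m\nabla t\times e_\varphi/y$, this gives \eqref{crocco}, and hence the momentum equation. The product of $\jj(v)$ with any bounded Borel function of $t$ is divergence free. By \eqref{phys}, this gives the equations of mass and energy, and condition 1), outside $S$.

On $S$, the fields $v$ and $v^\sharp$ have the same tangential part and the same normal flux $\varrho v_n$. This flux increases strictly with $v_n$ near a subsonic state, so $v=v^\sharp$. Thus \eqref{RH} holds. The shock is transonic and compressive because it is close to the spherical one.
\end{proof}

\section{A linear nonlocal problem in an exterior domain}\label{sec4}
\subsection{The Neumann problem}
The vorticity does not decay along the tail, so we use weights that depend only on $y$. Let $\zeta(r)$ be a smooth cut-off, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. Put
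\begin{gather*}
|f|_k=\sum_{i\le k}\norm{\zeta^i\nabla^if}_{C^\alpha(1\le r\le3)},\\
\norm f_{X_\beta}=|f|_2+\sup_{x\in\Omega}(1+y)^\beta\Big(|f(x)|+(1+y)^\alpha[f]_{\alpha;\,\Omega\cap B(x,(1+y)/2)}\Big),
\end{gather*}
and let $X=X_{1/2}$. The space $X_0$ is an algebra on which smooth functions act smoothly, $X$ is an ideal in it, and $r^{-1/2}\in X$. For $f\in X$, the mean of $|f|$ over the sphere of radius $r$ tends to zero as $r\to\infty$.

\begin{lemma}\label{lem41}
For $f\in X$ and $g\in C^{2,\alpha}(\Sp)$ there is a unique gradient $\mathcal S(f,g)=\nabla\phi\in X$ such that
\[
\di(A\nabla\phi+f)=0\ \text{ in }\Omega,\qquad (A\nabla\phi+f)\cdot e_r=g\ \text{ on }r=1 .
\]
It satisfies $\norm{\mathcal S(f,g)}_X\le C(\norm f_X+\norm g_{2,\alpha})$. If $f$ and $g$ have degree at most $n$, or are dipolar, the same holds for $\mathcal S(f,g)$.
\end{lemma}

\begin{proof}
Extend $f$ to $\R^3$ and put $\nabla\phi_1=-\nabla\Delta^{-1}\di f$. In this singular integral, the ball $B(x,(1+y)/2)$ is controlled by the H\"older seminorm. The rest is controlled by
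\[
\int_{|\tilde x-x|>(1+y)/2}(1+\tilde y)^{-1/2}|x-\tilde x|^{-3}\dd\tilde x\le C(1+y)^{-1/2}.
\]
With the interior Schauder estimate, this bounds the supremum in the norm of $\nabla\phi_1$.

The difference $\phi_2=\phi-\phi_1$ has the source $(A-I)\nabla\phi_1=O(r^{-4})$. The Lax--Milgram theorem gives $\phi_2\in L^6$ with $\nabla\phi_2\in L^2$. Schauder estimates on dyadic shells show that $\nabla\phi_2=O(r^{-3/2})$, with the corresponding H\"older bound. The bound on $|\nabla\phi|_2$ follows from the boundary Schauder estimates near $r=1$, and from the $C^{1,\alpha}$ estimate for equations in divergence form, applied to $\zeta\nabla\phi$ and then to $\zeta^2\nabla^2\phi$; see \cite{GT}.

For zero data, a spherical harmonic coefficient of $\phi$ of degree $\ell$ solves
\[
(r^2a_0\phi_\ell')'=\ell(\ell+1)\varrho_0\phi_\ell,\qquad \phi_\ell'(1)=0 .
\]
If $\ell=0$, it is constant. If $\ell\ge1$ and it is not zero, its modulus increases, so it grows like $r^\ell$. This is impossible for $\nabla\phi\in X$. The same argument, applied to the harmonics absent from the data, proves the last assertion.
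\end{proof}

\subsection{Separation of variables}
Call $\omega=\varpi\,e_1\times x$ \emph{admissible} if $|\omega|_1<\infty$ and $\varpi$ is bounded, axisymmetric, and zero outside some $Z_a$. We extend $\omega$ into $r<1$ by a fixed $C^{1,\alpha}$ reflection along rays, cut off so as to vanish for $r<\frac12$. The extension is axisymmetric and azimuthal, hence divergence free. Let
\[
b(x)=\frac1{4\pi}\int\frac{\omega(\tilde x)\times(x-\tilde x)}{|x-\tilde x|^3}\dd\tilde x .
\]
For $V\in\R$ and axisymmetric $j\in C^{2,\alpha}(\Sp)$, the field
\begin{equation}\label{zlin}
z[V,\omega,j]=Ve_1+b+\mathcal S\big((A-I)(Ve_1+b),\ j-(Ve_1+b)\cdot e_r\big)
\end{equation}
solves $\curl z=\omega$ and $\di(Az)=0$ in $\Omega$, with $Az\cdot e_r=j$ on $r=1$ and $z-Ve_1\in X$.

For $\ell\ge1$ put $\lambda_\ell=\ell(\ell+1)$. Let $h_\ell=r^{-\ell}(1+O(r^{-4}))$ be the Frobenius solution at infinity of
\[
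(h'/\varrho_0)'=\lambda_\ell h/(r^2a_0).
\]
Integrating backwards from infinity shows that $h_\ell>0$ and $h_\ell'<0$ on $[1,\infty)$. From $r^2\varrho_0q=m_0$ and the formula for $a_0$ one checks that $h_1=1/r$. Define $N_\ell=\int_{-1}^1(1-\mu^2)P_\ell'^2\dd\mu$ and
\[
I_\ell(\omega)=\frac1{N_\ell}\int_1^\infty\!\!\int_{-1}^1r^2h_\ell\,\varpi\,(1-\mu^2)P_\ell'(\mu)\dd\mu\dd r .
\]
Let $\Pi$ be the projection that removes the harmonics $\ell\le3$, and put $\norm\omega_*=|\omega|_1+\sup r^{-3/2}|\omega|$.

\begin{lemma}\label{lem42}
For admissible $\omega$, $z=z[V,\omega,j]$ and $\ell\ge1$,
\begin{equation}\label{modes}
h_\ell(1)(\mathcal Tz)_\ell=\frac{h_\ell'(1)}{\lambda_\ell\varrho_0(1)}\,j_\ell+I_\ell(\omega)+\frac32V\,1_{\{\ell=1\}} .
\end{equation}
Moreover, $\Pi\mathcal Tz=\mathcal T^\flat(\omega,j)$, where $\mathcal T^\flat$ is a linear operator defined for all axisymmetric azimuthal $\omega$ with $\norm\omega_*<\infty$, and
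\[
\norm{\mathcal T^\flat(\omega,j)}_{3,\alpha}\le C(\norm\omega_*+\norm j_{2,\alpha}).
\]
For all such $\omega$, the coefficients of $\mathcal T^\flat(\omega,j)$ with $\ell\ge4$ are given by \eqref{modes}.
\end{lemma}

\begin{proof}
Write $r^2a_0z_r=\sum Y_\ell P_\ell$, $rz_\theta=\sum\Psi_\ell\,\p_\theta P_\ell$ and $\omega\cdot e_\varphi=\sum\omega_\ell\,\p_\theta P_\ell$. Then $(\mathcal Tz)_\ell=\Psi_\ell(1)$, $Y_\ell(1)=j_\ell$, and
\[
Y_\ell'=\lambda_\ell\varrho_0\Psi_\ell,\qquad \Psi_\ell'-Y_\ell/(r^2a_0)=r\omega_\ell .
\]
Consequently
\[
\Big(\Psi_\ell h_\ell-\frac{Y_\ell h_\ell'}{\lambda_\ell\varrho_0}\Big)'=r\omega_\ell h_\ell .
\]
The integral of the right side over $(1,\infty)$ is $-I_\ell(\omega)$. Since $z-Ve_1\in X$, the bracket tends to $3V/2$ at infinity if $\ell=1$, and to $0$ otherwise. This is \eqref{modes}.

Define $b^\flat$ like $b$, after subtracting from the kernel its Taylor polynomial of degree $2$ at $x=0$. Splitting the integral at $|\tilde x|=2|x|$ gives $|b^\flat|\le C\norm\omega_*(1+r)^{5/2}$. Also $\curl b^\flat=\omega$ and $\di b^\flat=0$, as one sees by truncating $\omega$ to large balls. Interior estimates then bound $|b^\flat|_2$ and $\norm{(A-I)b^\flat}_X$ by $C\norm\omega_*$. Let $z^\flat$ be \eqref{zlin} with $b^\flat$ in place of $Ve_1+b$, and put $\mathcal T^\flat(\omega,j)=\Pi\mathcal Tz^\flat$. The estimate follows from Lemma \ref{lem41}. Since $z^\flat=O(r^{5/2})$, the bracket above still tends to zero for $\ell\ge4$, so \eqref{modes} holds for these $\ell$. For admissible $\omega$, comparing coefficients gives $\Pi\mathcal Tz=\mathcal T^\flat(\omega,j)$.
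\end{proof}

\subsection{The limit operator}
Transporting $s$ along the rays gives the vorticity
\[
\omega^0[s]=m_0^{-1}\varrho_0^\gamma\,s'(\mu)\,e_1\times x .
\]
Since $s'(\mu)\,e_1\times e_r=\nabla_{\Sp}s\times e_r$, we have $\norm{\omega^0[s]}_*\le C\norm s_{2,\alpha}$. Transporting $s$ along the streamlines of Rankine's flow leads instead to the functionals
\[
K_\ell s=\iint_{\tau>0,\ (1-\mu)\tau^2<1}\tau^{2-\ell}\,s'\big(\mu-(1-\mu^2)\tau^2\big)(1-\mu^2)P_\ell'(\mu)\dd\mu\dd\tau,\qquad \ell=1,2 .
\]
On the axisymmetric functions in $C^{3,\alpha}(\Sp)$ define
\[
\mathcal As=\Big(s(-1),\ K_1s,\ K_2s,\ s_3,\ \nu\Pi s+\mathcal T^\flat(\omega^0[s],-\gamma m_0s)\Big).
\]
This operator does not depend on $M$ or $\delta$.

\begin{proposition}\label{prop}
$\mathcal A$ is an isomorphism onto $\R^4\times\Pi C^{3,\alpha}(\Sp)$, all functions being axisymmetric.
\end{proposition}

\begin{proof}
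By \eqref{modes}, the last component multiplies $s_\ell$, for $\ell\ge4$, by
\[
\nu+\frac1{h_\ell(1)}\Big(\frac{\gamma m_0|h_\ell'(1)|}{\lambda_\ell\varrho_0(1)}+\frac1{m_0}\int_1^\infty r^2h_\ell\varrho_0^\gamma\dd r\Big)>0 .
\]
So it depends only on $\Pi s$, and is injective on $\Pi C^{3,\alpha}$. It is $\nu$ times the identity plus a compact operator, because the second term is bounded from $C^{2,\alpha}$ to $C^{3,\alpha}$. Hence it is invertible on $\Pi C^{3,\alpha}$.

The fourth component determines $s_3$. The first determines the additive constant, on which $K_1$ and $K_2$ vanish. It remains to show that $(K_1,K_2)$ is invertible on the span of $1+\mu$ and $(1+\mu)^2$. The substitution $t=\mu-(1-\mu^2)\tau^2$ gives
\[
K_1s=\frac12\int_{-1}^1\big(s(\mu)-s(-1)\big)\dd\mu,\qquad
K_2s=\frac32\int_{-1}^1\mu\sqrt{1-\mu^2}\int_{-1}^\mu\frac{s'(t)}{\sqrt{\mu-t}}\dd t\dd\mu .
\]
On the two functions, $K_1$ takes the values $1$ and $\frac43$, and $K_2$ takes the values
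\[
3\int_{-1}^1\mu(1+\mu)\sqrt{1-\mu}\dd\mu\qquad\text{and}\qquad4\int_{-1}^1\mu(1+\mu)^2\sqrt{1-\mu}\dd\mu .
\]
The determinant is $4\int_{-1}^1\mu^2(1+\mu)\sqrt{1-\mu}\dd\mu>0$.
\end{proof}

\section{Existence of wind flows}\label{sec5}
\subsection{The iteration sets}
Put $L=(2m_0/\eps)^{1/2}$. Then $L$ is comparable with $M^{-1/2}$, and $\eta L^2$ with $\delta M$. Define
\begin{gather*}
\mathcal K=\{s\text{ axisymmetric}:\ \norm s_{3,\alpha}\le\eta\},\\
\mathcal W=\{\omega\text{ admissible}:\ \varpi=0\text{ outside }Z_{2L},\ \ \sup|\varpi|+|\omega|_1\le C_*\eta\}.
\end{gather*}
The constant $C_*$ is fixed in Lemma \ref{lem53} and depends only on the spherical background. We give $\mathcal K$ the topology of $C^3$, and $\mathcal W$ the weak-$*$ topology of $\varpi$ in $L^\infty$. Then $\mathcal K\times\mathcal W$ is convex, compact and metrizable.

\subsection{Construction of the iteration mapping}
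Let $(s,\omega)\in\mathcal K\times\mathcal W$. We determine in turn the velocity, the heliopause, a new vorticity and a new shock.

\begin{lemma}[Velocity]\label{lem51}
Problem \eqref{divcurl} has a solution $z=z[\eps,\omega,j]+w$, where $w$ is a gradient with $\norm w_X\le CM^2$, and $w$ is unique in this ball. Moreover,
\begin{equation}\label{zest}
\norm z_{X_0}\le CM,\qquad |z-\eps e_1|\le CM(\delta+r^{-2}),
\end{equation}
and $w$ differs from a field of degree at most $2$ by $O(M^{9/4})$ in $X$.
\end{lemma}

\begin{proof}
We have $|\omega|\le C\eta L$, with support in $Z_{2L}$. After scaling by $L$, the usual estimates of the Biot--Savart integral give
\[
|b|\le C\eta L^2(1+y/L)^{-1},\qquad |b(x)-b(\tilde x)|\le C\eta L^{3/2}|x-\tilde x|^{1/2}.
\]
Also $b$ is harmonic for $y>2L$, and $b(0)$ is parallel to $e_1$. Put $b'=b-b(0)$. With the interior estimates for $|b'|_2$ we obtain
\[
\norm b_{X_0}\le C\delta M,\qquad \norm b_X\le CM^{3/4},\qquad \norm{r^{-1}b'}_X\le CM^{5/4}.
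\]
The field $z^{(1)}=z[\eps+b(0)\cdot e_1,\,0,\,j^{(1)}]$ is dipolar. By the ordinary differential equation for its potential, it equals $\eps e_1+b(0)+O(Mr^{-2})$. By Lemma \ref{lem41},
\begin{equation}\label{split}
\norm{z[\eps,\omega,j]-z^{(1)}-b'}_X\le CM^{5/4}.
\end{equation}

In view of \eqref{J}, the equation for $w$ is
\[
w=\mathcal S\big(\mathbf n(z)-\mathbf n(\eps e_1)+r^{-2}\mathcal Q,\ -\mathbf n(\eps e_1)\cdot e_r\big).
\]
For $\norm w_X\le M$ we have $\norm{r^{-2}\mathcal Q}_X\le CM^2$ and
\[
\norm{\mathbf n(z)-\mathbf n(\eps e_1)}_X\le CM^2\norm{z-\eps e_1}_X\le CM^{11/4}.
\]
The right side of the equation has Lipschitz constant $O(M)$ in $w$. The contraction principle gives $w$, and \eqref{zest} follows from \eqref{split}.

Finally, replace $\mathcal Q$ by its quadratic part, and in that part replace $z$ by $z^{(1)}$ and $\xi$ by $\xi^{(1)}$. Since $\norm{r^{-1}(z-z^{(1)})}_X\le CM^{5/4}$, this changes $r^{-2}\mathcal Q$ by $O(M^{9/4})$ in $X$. The resulting field has degree at most $2$, and $\mathcal S$ preserves this property.
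\end{proof}

The field $z$ lies in $W^{1,n}_{\rm loc}$ for every finite $n$. Indeed, this holds for $b$, and the difference quotients of the potential of $z-b$ solve a linear elliptic equation in divergence form with continuous coefficients.

Define $t$ by \eqref{t}, and write
\[
t=\mu-(1-\mu^2)k .
\]
Then $(1-\mu^2)k=\int_\mu^1g\dd\mu'=-\int_{-1}^\mu g\dd\mu'$, where $g=r^2J\cdot e_r/m-1$. So $k$ is continuous up to the axis. By \eqref{J} and \eqref{zest}, $g=\eps r^2\mu/m+O(\delta Mr^2+M)$. Therefore
\begin{equation}\label{k}
|k-r^2/L^2|\le C(\delta r^2/L^2+M).
\end{equation}

\begin{lemma}[Heliopause]\label{lem52}
We have $t\le1$. The set $T^+=\{(1-\mu)k<1\}$ agrees with $\{t>-1\}$ off the axis, and lies in $Z_{2L}$. Its boundary in $\Omega$ is a connected $C^1$ surface $\Gamma$, on which $|(1-\mu)r^2/L^2-1|\le C\delta$.
\end{lemma}

\begin{proof}
We have $1-t=(1-\mu)(1+(1+\mu)k)$ and $1+t=(1+\mu)(1-(1-\mu)k)$. With \eqref{k}, this gives everything except the regularity and connectedness of $\Gamma$.

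For $x_1\ge L$ we have $J_1\ge\eps/2$, so $\p_yt<0$ off the axis, and $\Gamma$ is a $C^1$ graph over $x_1$. The remaining part of $\Gamma$ has diameter $O(L)$. Near it, $\Gamma$ is the zero set of $f=(1+t)/y^2$. By \eqref{k}, $\tilde f(x)=L^2f(Lx)$ is within $C\delta$ of
\[
f_R=\frac1{(1-\mu)r^2}-1,
\]
whose zero set is regular. It suffices to show that $\tilde f$ is close to $f_R$ in $C^1$ for small $\delta$. Away from the axis this follows from \eqref{zest}, since $J$ determines $\nabla t$.

It remains to treat a ball of radius comparable with $L$ around the stagnation point $-Le_1/\sqrt2$ of Rankine's flow. There $v=H(|J|^2)J$, with $H$ smooth and $H(0)=1$, and
\[
J_1=-m(2f+y\p_yf),\qquad J_y=my\,\p_1f .
\]
Regard $y$ as the radial variable in $\R^4$, so that $f$ is a function on an open subset of $\R^5$. Let $\Delta_4$ and $\Delta_5$ be the Laplacians of these spaces. The curl equation becomes
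\[
mH\Delta_5f+2mH'J_1^2\Delta_4f=\varpi-2H'\,\frac{J_y}y\,(J\cdot\p_1J-J_1\p_yJ_y).
\]
The difference quotient argument above bounds $J(L\,\cdot)/\eps$ in $W^{1,n}$, uniformly in $M$ and $\delta$. We also have $|J_y/y|\le|\nabla J|$ and $mf=-\int_0^1J_1(x_1,\tau y)\tau\dd\tau$. Hence $\nabla\tilde f$ and $y\nabla^2\tilde f$ are square integrable for the measure $y\dd y\dd x_1$, so that $\tilde f\in H^2$ in $\R^5$.

After scaling, the equation reads $\Delta_5\tilde f+O(M^2)\Delta_4\tilde f=\tilde g$. Its coefficient is continuous, and $\tilde g$ is bounded in every $L^n$. The $W^{2,n}$ theory \cite[Chapter 9]{GT} bounds $\tilde f$ in $C^{1,1/2}$ on a smaller ball. Interpolation with the bound on $\tilde f-f_R$ completes the proof.
\end{proof}

Let $\tilde\varpi$ be the right side of \eqref{vort}, with $1_{T^+}$ in place of $1_{\{t>-1\}}$, and put $\tilde\omega=\tilde\varpi\,e_1\times x$.

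\begin{lemma}[New vorticity]\label{lem53}
For a suitable $C_*$ we have $\tilde\omega\in\mathcal W$. Moreover,
\begin{gather}
\norm{\Sigma-s}_{2,\alpha}+\norm{\tilde\omega-\omega^0[s]}_*\le C\delta\eta,\label{e1}\\
\big|m_0N_\ell L^{\ell-3}I_\ell(\tilde\omega)-K_\ell s\big|\le C\delta^{1/2}\eta\qquad(\ell=1,2),\label{e2}\\
\big|m_0I_3(\tilde\omega)/\log L-s_3\big|\le C\delta\eta .\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: the region $r\le3$.} Near the pole $\mu=1$ use equal-area coordinates $\mathbf y\in\R^2$, with $|\mathbf y|^2=2(1-\mu)$. Then $(1+\mu)k=\int_0^1g(r,\sqrt\tau\,\mathbf y)\dd\tau$, and a similar formula holds at the other pole. Hence $|k|_2\le C|g|_2\le CM$.

Let $\Lambda(x)\in\Sp$ have the same azimuth as $x$ and first coordinate $t(x)$. In these coordinates, $\Lambda$ is the map $\mathbf y\mapsto\mathbf y\sqrt{1+(1+\mu)k}$. So $|\Lambda-e_r|_2\le CM$. On $r=1$ we have $\Sigma\circ\Lambda=\sigma^\sharp-\sigma_\infty$ and $\norm{s\circ\Lambda-s}_{2,\alpha}\le CM\norm s_{3,\alpha}$. With \eqref{data}, this gives the bound on $\Sigma-s$. For $r\le3$,
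\[
\Sigma'(t)\,e_1\times x=\frac{r\,(\nabla_{\Sp}\Sigma\times e_r)\circ\Lambda}{\sqrt{(1+(1+\mu)k)(1-(1-\mu)k)}} .
\]
It follows that $|\tilde\omega-\omega^0[s]|_1\le C\norm{\Sigma-s}_{2,\alpha}+CM\norm s_{3,\alpha}\le C\delta\eta$.

By \eqref{poles}, we now have $\sup|\tilde\varpi|+|\tilde\omega|_1\le(C_0+C\delta)\eta$, where $C_0$ depends only on the spherical background. Take $C_*=C_0+1$. Then $\tilde\omega\in\mathcal W$ by Lemma \ref{lem52}.

\emph{Step 2: the weighted bound.} Throughout $T^+$,
\begin{equation}\label{e4}
m_0\tilde\varpi=\varrho_0^\gamma s'(t)+O(\delta\eta).
\end{equation}
The shell $1<r\le L/\log L$ lies in $T^+$, and there $|t-\mu|\le C(\log L)^{-2}$. By \eqref{poles}, we may replace $s'(t)$ by $s'(\mu)$ in \eqref{e4} on this shell. Outside it, $r^{-3/2}(|\tilde\omega|+|\omega^0[s]|)\le C\eta r^{-1/2}\le\delta\eta$. This proves \eqref{e1}.

\emph{Step 3: the third harmonic.} Since $r^2h_3\varrho_0^\gamma=r^{-1}+O(r^{-5})$, the same shell contributes
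\[
s_3\log(L/\log L)+O(\eta+\delta\eta\log L)
\]
to $m_0I_3(\tilde\omega)$. We have $\int(1-\mu^2)1_{T^+}\dd\mu\le C\min\{1,L^4/r^4\}$. So the rest of $T^+$ contributes $O(\eta\log\log L)$. This proves \eqref{e3}.

\emph{Step 4: the first two harmonics.} Put $r=L\tau$ and use the measure $\tau^{2-\ell}(1-\mu^2)\dd\mu\dd\tau$. For $\ell=1,2$ it gives finite mass to the set $\{(1-\mu)\tau^2<2\}$, which contains $T^+$. By \eqref{k}, $T^+$ differs from $\{(1-\mu)\tau^2<1\}$ by a set of measure $O(\delta)$. On the intersection of these two sets, $t=\mu-(1-\mu^2)\tau^2+O(\delta)$. By \eqref{poles}, the corresponding change in $s'$ is $O(\delta^{1/2}\eta)$. Finally, $r^\ell h_\ell\varrho_0^\gamma$ is bounded and tends to $1$ as $L\to\infty$ for each $\tau>0$. Inserting \eqref{e4} into $I_\ell$ gives \eqref{e2}.
\end{proof}

We can now update the shock. Let $\tilde z=z[\eps,\tilde\omega,j]+\tilde w$ be the velocity that Lemma \ref{lem51} assigns to $(s,\tilde\omega)$. Put $\mathfrak e=\mathcal T\tilde z-\phi^\sharp$ and
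\[
\mathcal G=\Big(\Sigma(-1),\ \frac{m_0N_1h_1(1)}{L^2}\,\mathfrak e_1,\ \frac{m_0N_2h_2(1)}{L}\,\mathfrak e_2,\ \frac{m_0h_3(1)}{\log L}\,\mathfrak e_3,\ \Pi\mathfrak e\Big).
\]

\begin{lemma}[New shock]\label{lem54}
$\mathcal G-\mathcal As=O(\delta^{1/2}\eta)$ in $\R^4\times\Pi C^{3,\alpha}(\Sp)$.
\end{lemma}

\begin{proof}
The first component is covered by \eqref{e1}. For the next three we use \eqref{modes}, \eqref{data} and Lemma \ref{lem51}. Since $h_1=1/r$, the thrust relation \eqref{match} gives
\[
\mathfrak e_1=I_1(\tilde\omega)+\frac32\eps-\frac{j_1}{2\varrho_0(1)}-\phi^\sharp_1+O(M^2)=I_1(\tilde\omega)+O(\delta^2M).
\]
Dipolar terms do not contribute to $\ell=2$, and terms of degree at most $2$ do not contribute to $\ell=3$. Hence
\[
h_2(1)\mathfrak e_2=I_2(\tilde\omega)+O(M^2),\qquad h_3(1)\mathfrak e_3=I_3(\tilde\omega)+O(\eta).
\]
After division by $L^2$, $L$ and $\log L$ respectively, the three errors are $O(\delta\eta)$. Now apply \eqref{e2} and \eqref{e3}. For the last component, Lemma \ref{lem42}, \eqref{data} and \eqref{e1} give
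\begin{align*}
\Pi\mathfrak e&=\mathcal T^\flat(\tilde\omega,j)-\Pi\phi^\sharp+O(M^{9/4})\\
&=\mathcal T^\flat(\omega^0[s],-\gamma m_0s)+\nu\Pi s+O(\delta\eta).\qedhere
\end{align*}
\end{proof}

\subsection{A fixed point}
Put $\tilde s=s-\mathcal A^{-1}\mathcal G$. By Proposition \ref{prop} and Lemma \ref{lem54}, $\norm{\tilde s}_{3,\alpha}\le C\delta^{1/2}\eta\le\eta$ for small $\delta$. So $(s,\omega)\mapsto(\tilde s,\tilde\omega)$ maps $\mathcal K\times\mathcal W$ into itself.

To prove continuity, let $(s^n,\omega^n)\to(s,\omega)$. The shock data converge in $C^2$, and the Biot--Savart fields converge locally uniformly. The bounds in $X$ give compactness for locally uniform convergence, and for $C^2$ convergence near $r=1$. By the uniqueness assertions of Lemmas \ref{lem41} and \ref{lem51}, $z^n\to z$ in this sense. Hence $k^n\to k$ locally uniformly and $(\Sigma^n)'\to\Sigma'$ uniformly. Since $\Gamma$ has measure zero, $\tilde\varpi^n\to\tilde\varpi$ almost everywhere, and so weak-$*$. Repeating the argument for $\tilde z^n$ gives $\mathcal G^n\to\mathcal G$ in $\R^4\times C^3$. Since $\mathcal A$ is injective and continuous for the $C^3$ topology, every limit point of $\tilde s^n$ in $\mathcal K$ equals $\tilde s$.

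The Schauder--Tychonoff theorem now gives a fixed point. There $\tilde\omega=\omega$ and $\mathcal G=0$, so Problem (P1) is solved. Lemmas \ref{lem32} and \ref{lem52} give a solution of \eqref{euler} with properties (i)--(iii) of Theorem \ref{thm2}. It satisfies conditions 1) and 2) of Definition \ref{def}, with $a=2L$.

\subsection{Behaviour at infinity}
It remains to verify condition 3). Since $z-\eps e_1\in X$, this condition holds as $y\to\infty$, uniformly in $x_1$. So consider translates $v(\cdot+\lambda e_1)$ with $\lambda\to\pm\infty$. Along a subsequence they converge locally uniformly to an axisymmetric field $v_*$ on $\R^3$, with
\[
\di\jj(v_*)=0,\qquad |v_*-\eps e_1|\le C\min\{\delta M,\,(1+y)^{-1/2}\}.
\]
Write $\curl v_*=\omega_*e_\varphi$. If $\lambda\to-\infty$, then $\omega_*=0$. If $\lambda\to+\infty$, then
\[
\omega_*=m^{-1}\varrho(v_*)^\gamma\Sigma'(t_*)\,y,\qquad t_*=1-\frac1m\int_0^y\jj(v_*)\cdot e_1\,y'\dd y',
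\]
where $\Sigma'$ is extended by zero below $-1$. In both cases $\omega_*=0$ for $y\ge2L$.

We claim that $v_*$ does not depend on $x_1$. Fix $h\in\R$ and put
\[
\hat v=v_*(\cdot+he_1)-v_*,\qquad \beta(x_1,y)=\int_y^\infty\big(\omega_*(x_1+h,y')-\omega_*(x_1,y')\big)\dd y' .
\]
Then $\curl(\hat v-\beta e_1)=0$, and $\di(\hat v+\mathsf B\hat v)=0$ for a matrix $\mathsf B=O(M^2)$. Both $\hat v$ and $\beta$ belong to $L^2$ with the weight $(1+r/L)^{-5/2}$. This space contains no non-zero harmonic function, by the mean value property. Hence
\[
\hat v-\beta e_1=-\nabla\Delta^{-1}\di(\beta e_1+\mathsf B\hat v).
\]
The weight belongs to the Muckenhoupt class $A_2$, with a constant independent of $L$. Calder\'on--Zygmund operators are bounded on such weighted spaces \cite[Chapter V]{Stein}. So $\norm{\hat v}\le C\norm\beta$ in the weighted norm.

If $\lambda\to-\infty$, then $\beta=0$. Otherwise $t_*$ decreases as a function of $y^2$, at a rate comparable with $L^{-2}$. For $y\le2L$, its values on the sections $x_1$ and $x_1+h$ differ by at most $C\int_0^{2L}|\hat v|\,y\dd y$. So the values of $y^2$ at which a given level in $[-1,1]$ is attained on the two sections differ by at most $CL^2$ times this integral. The extended function $\Sigma'$ has supremum and total variation $O(\eta)$, by \eqref{poles}. Therefore
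\[
|\beta|\le C\eta L^2\int_0^{2L}|\hat v|\,y\dd y\le\frac{C\delta}{L^2}\int_0^{2L}|\hat v|\,y\dd y ,
\]
and $\beta=0$ for $y\ge2L$. The weight varies by a bounded factor on each disc $y\le2L$. Hence $\norm\beta\le C\delta\norm{\hat v}$, and $\hat v=0$ for small $\delta$. This proves the claim.

The divergence equation now shows that $v_*$ is parallel to $e_1$. By the momentum equation the limit pressure is constant, and letting $y\to\infty$ shows that it equals $p_\infty$. At limits of points outside $T$ we have $\sigma=\sigma_\infty$, so \eqref{phys} gives $v_*=\eps e_1$ there. As this holds for every subsequential limit, condition 3) follows. The proof of Theorem \ref{thm2} is complete. \qed

\end{document}
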